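\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}

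\begin{document}

\title[A $v$-adic form of Andr\'e's period conjecture]{Crystalline periods of $t$-motives and a $v$-adic form of Andr\'e's period conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a finite place $v$ of $k=\FF_q(\theta)$. We prove the crystalline analogue of Andr\'e's generalized period conjecture for mixed $t$-motives over $\CC_v$. The field of definition may be transcendental and the reduction may be bad. Together with its field of definition, the crystalline periods of a motive have transcendence degree at least $\dim\Gamma-\dim U$ over $k$. Here $\Gamma$ is the motivic Galois group, and $U$ is a unipotent monodromy group which is trivial for good reduction. Equality holds over $\bar k$. We also show that the $r$ parameters of the Tate uniformization of a rank $r$ Drinfeld module over $\bar k$ without extra endomorphisms are algebraically independent. The main tool is a zero estimate for Frobenius difference equations which is uniform in their coefficients.
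\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Grothendieck's period conjecture predicts that the periods of a motive over $\overline{\mathbb Q}$ have transcendence degree equal to the dimension of its motivic Galois group. Andr\'e \cite[Chap.~23]{An04} proposed a stronger statement for motives over any subfield of $\CC$: the periods and the field of definition together should have at least this transcendence degree. His conjecture contains that of Schanuel. It also contains the Mahler--Manin conjecture on the transcendence of the Tate parameter of an elliptic curve, whose complex and $p$-adic forms were proved in \cite{BDGP}.

Over $k=\FF_q(\theta)$, the analogue of Grothendieck's conjecture at the infinite place is a theorem of Papanikolas \cite{P08}, based on the criterion of \cite{ABP}. At a finite place $v$, the relevant periods come from the crystalline--de~Rham comparison of Hartl--Kim \cite{HK}. Chang, Wei and Yu \cite{CWY} computed them for Carlitz motives with complex multiplication and proved their algebraic independence. They observed that the transcendence degree agrees with the dimension of the motivic Galois group, and suggested that this reflects a $v$-adic analogue of Papanikolas' theorem \cite[\S4.1]{CWY}. That analogue is formulated by Wei in \cite{We}. When $\deg v=1$, Chen \cite{Ch} proved a $v$-adic linear independence criterion. Matsuzuki \cite{Ma} applied it to Carlitz multiple polylogarithms, following the approach of Ancona--Fr\u{a}\c{t}il\u{a} \cite{AF} to $p$-adic periods.

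The periods in these works belong to motives over $\bar k$ with good reduction. Our aim is to treat every mixed $t$-motive at every finite place, with neither restriction.

\subsection{Crystalline periods of $t$-motives}
Let $\CC_v$ be the completion of an algebraic closure of $k_v$. Let $L\subset\CC_v$ be any algebraically closed subfield containing $k$, and let $M$ be a $t$-motive over $L$ with motivic Galois group $\Gamma_M$.

Every tensor construction on $M$ has a largest crystalline part, which comes with a comparison map to the de~Rham module. Let $\cP_v(M)$ be the field generated over $L$ by the matrix entries of these maps. Let $U_M$ be the subgroup of $\Gamma_M$ fixing all the crystalline parts (see Definition~\ref{def:periods}). If $M$ has good reduction, then $U_M=1$, and $\cP_v(M)$ is generated over $L$ by the usual crystalline--de~Rham period matrix.

\begin{theorem}\label{thm:main}
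{\rm (See Section~\ref{sec:pfmain}.)} Let $M$ be a mixed $t$-motive over $L$. Then $U_M$ is unipotent, and
\[
\trdeg_L\cP_v(M)\ \le\ \dim\Gamma_M-\dim U_M\ \le\ \trdeg_k\cP_v(M).
\]
In particular, both inequalities are equalities when $L=\bar k$.
\end{theorem}

\begin{corollary}\label{cor:good}
If $M$ is mixed and has good reduction, then $\trdeg_k\cP_v(M)\ge\dim\Gamma_M$.
\end{corollary}

This is the crystalline analogue of Andr\'e's conjecture. Mixed $t$-motives include those attached to Drinfeld modules, to their logarithms, and to multiple polylogarithms. For the motives of \cite{CWY} one recovers the independence theorem of \cite[\S1.3]{CWY}.

As another example, take a rank $r$ Drinfeld module over $\CC_v$ with good reduction and no extra endomorphisms. Among its $r$ coefficients and its $r^2$ crystalline periods, at least $r^2$ are algebraically independent over $k$.

\subsection{Algebraic independence in the Tate uniformization}
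Let $\phi$ be a Drinfeld module over $\CC_v$, with $\phi_t=\theta+g_1\tau+\dots+g_r\tau^r$. A \emph{Tate datum} for $\phi$ consists of
\begin{itemize}
\item a Drinfeld module $\rho_t=\theta+h_1\tau+\dots+h_s\tau^s$ with good reduction, where $1\le s<r$;
\item a discrete free $\FF_q[t]$-submodule $\Lambda\subset\rho(\CC_v)$ of rank $r-s$, whose exponential $e_\Lambda(x)=x\prod_{0\ne\lambda\in\Lambda}(1-x/\lambda)$ satisfies $e_\Lambda\rho_t=\phi_te_\Lambda$.
\end{itemize}
By \cite[\S7]{Dr}, a stable model of a Drinfeld module over $\bar k$ with bad reduction has such a datum.

\begin{theorem}\label{thm:tate}
{\rm (See Section~\ref{sec:tate}.)} Let $(\rho,\Lambda)$ be a Tate datum for $\phi$, and let $\lambda_1,\dots,\lambda_{r-s}$ be a basis of $\Lambda$. If $\End(\phi)=\FF_q[t]$, then
\[
\trdeg_k k(g_1,\dots,g_r,\,h_1,\dots,h_s,\,\lambda_1,\dots,\lambda_{r-s})\ \ge\ r.
\]
In particular, if $\phi$ is defined over $\bar k$, then $h_1,\dots,h_s,\lambda_1,\dots,\lambda_{r-s}$ are algebraically independent over $\bar k$.
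\end{theorem}

This is an analogue of the Mahler--Manin conjecture in every rank, with algebraic independence in place of transcendence. For the transcendence statement in rank two, see Ably--Denis--Recher \cite{ADR}.

\subsection{A criterion over arbitrary fields}
Both theorems follow from one statement about difference equations. Let $\HH$ be the completion of $\CC_v(t)$ for the Gauss norm, and write $f^{(j)}$ for the $j$-th Frobenius twist. Suppose that
\begin{equation}\label{eq:diff}
\psi=\Phi\,\psi^{(1)},\qquad \Phi\in\GL_r(L(t)),\quad\psi\in\HH^r.
\end{equation}
For large $j$ the value $\psi^{(j)}(\theta)$ is defined, and the field $L(\psi)_\theta:=L(\psi^{(j)}(\theta))$ does not depend on $j$ (Corollary~\ref{cor:mero}).

\begin{theorem}\label{thm:crit}
{\rm (See Section~\ref{sec:count}.)} For every solution of \eqref{eq:diff},
\[
\trdeg_L L(\psi)_\theta\ \le\ \trdeg_{L(t)}L(t)(\psi)\ \le\ \trdeg_k L(\psi)_\theta .
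\]
\end{theorem}

\noindent\textit{Strategy of the proof.} The content is the second inequality. Since $L$ may be transcendental, Liouville's inequality is not available. We proceed as follows.
\begin{itemize}
\item[(1)] After a change of variables, $\psi$ is obtained from a vector $F(t,Y)$ of power series over $\FF_q(t)$ by substituting a tuple $y$ of small elements of $L$ for $Y$.
\item[(2)] For a polynomial $E$ of degree $X$ in $t,Y,F$, we prove an Artin--Rees property, with exponent polynomial in $X$, for the ideal of $t$-coefficients of $E$. It shows that the dominant part of $E(t,y)$ has degree $O(X\log X)$ in $t$. This holds for every $y$, however small $E(t,y)$ may be.
\item[(3)] It follows that the evaluation $E(t,y)\mapsto E(\theta,y^Q)$ is injective for a power $Q$ of $q$ of size $X\log X$.
\item[(4)] We compare the $\FF_q$-dimensions of the source and the target.
\end{itemize}

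\begin{remark}
The idea of treating function field periods as values of Mahler functions is due to Denis \cite{Den}. See also Fernandes \cite{Fe}, and the work of Adam described in \cite[\S1.4]{CWY}. In one variable, step (2) is a weak form of Nishioka's multiplicity estimate. Her book \cite{Ni} also treats complex Mahler functions of one variable at transcendental points. The degree bound for blow-ups that we use is the one in \cite{EL}. Schanuel-type statements for Drinfeld exponentials are discussed by Kowalski \cite[\S6.2]{Ko}, who points to recent work of Todorov that we have not consulted. Our method is specific to positive characteristic and gives nothing for Morita's $p$-adic gamma function.
\end{remark}

\subsection{Organization of this paper}
Section~\ref{sec:periods} puts \eqref{eq:diff} in a normal form and defines crystalline periods for arbitrary reduction. Section~\ref{sec:rel} deduces Theorems~\ref{thm:main} and~\ref{thm:tate} from Theorem~\ref{thm:crit}. The zero estimate is proved in Section~\ref{sec:zero}, and Theorem~\ref{thm:crit} in Section~\ref{sec:crit}. These last two sections depend only on Sections~\ref{sec:not} and~\ref{sec:normal}.

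\section{Crystalline periods for arbitrary reduction}\label{sec:periods}

\subsection{Notation}\label{sec:not}
We identify the residue field of $\CC_v$ with $\Fb\subset\CC_v$, and let $\varepsilon\in\Fb$ be the residue of $\theta$. The Gauss norm on $\HH$ is $\|\cdot\|$. Its valuation ring is $\HH^\circ$, and its residue field is the subfield $\Fb(t)$.

The twist $f\mapsto f^{(1)}$ fixes $t$ and raises elements of $\CC_v$ to the $q$-th power. It is an automorphism of $\HH$ with $\|f^{(1)}\|=\|f\|^q$, and its fixed field is $\FF_q(t)$.

Let $\EE\subset\HH$ be the ring of functions that are rigid analytic on the complement in $\CC_v$ of some finite subset of $\Fb$. Elements of $\EE$ can be evaluated at $\theta$.

\subsection{A normal form for Frobenius difference equations}\label{sec:normal}
Let $\be=(1,0,\dots,0)^{\rm tr}$ and $B_0=\operatorname{diag}(1,0,\dots,0)$, both of size $r+1$.

\begin{lemma}\label{lem:normal}
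Let $\psi$ satisfy \eqref{eq:diff}. There are $\psi_0\in\bar k(t)^r$, $\mu\in k^\times$ and $\omega\in\HH$ such that, with $\chi=(\psi-\psi_0)/\mu$, the column vector $f=\omega\cdot(1,\chi)$ satisfies
\[
\|f-\be\|<1,\qquad f=(B_0+\Delta^{-1}B_1)f^{(1)}.
\]
Here $0\ne\Delta\in\FF_q[t]$, and $B_1$ is a matrix over $L[t]$ with $\|B_1\|<1$.
\end{lemma}

\begin{proof}
Choose $\mu$ so that $\Phi'=\mu^{q-1}\Phi$ has norm less than $1$. Since $\bar k(t)$ is dense in $\HH$, we may choose $\psi_0$ with $\|\chi\|<1$. Then
\begin{equation}\label{eq:chi}
\chi=b+\Phi'\chi^{(1)},\qquad b=(\Phi\psi_0^{(1)}-\psi_0)/\mu\in L(t)^r,
\end{equation}
and this equation forces $\|b\|<1$.

Let $\delta\in L[t]$ be a common denominator of $b$ and $\Phi'$ with $\|\delta\|=1$. After multiplying $\delta$ by a nonzero element of $\Fb[t]$, we may assume that its reduction $\Delta$ lies in $\FF_q[t]$. Now take
\[
\omega=\prod_{i\ge0}(\delta/\Delta)^{(i)},\qquad
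B_1=\begin{pmatrix}\delta-\Delta&0\\ \delta b&\delta\Phi'\end{pmatrix}.\qedhere
\]
\end{proof}

Let $y=(y_1,\dots,y_a)$ list the coefficients of the entries of $B_1$, followed by $v$. Thus $y_i\in L$ and $|y_i|<1$. Replacing each $y_i$ by an indeterminate $Y_i$ turns $B_0+\Delta^{-1}B_1$ into a matrix $B(t,Y)$ of degree at most one in $Y$.

Fix an integer $e$ larger than the degrees of $\Delta$ and $B_1$, and put
\[
\cR=\FF_q[t,\Delta^{-1}],\qquad \cR_n=\{P/\Delta^n\mid P\in\FF_q[t],\ \deg P\le en\}.
\]
The spaces $\cR_n$ increase, exhaust $\cR$, and satisfy $\cR_n\cR_{n'}\subset\cR_{n+n'}$.

We twist $\cR[\![Y]\!]$ by $Y_i\mapsto Y_i^q$, which is compatible with the substitution $Y=y$. Since $B^{(n)}\be\equiv\be$ modulo $(Y)^{q^n}$, the limit
\[
F(t,Y)=\lim_{n\to\infty}BB^{(1)}\cdots B^{(n-1)}\be\ \in\cR[\![Y]\!]^{r+1}
\]
exists and agrees with the $n$-th term modulo $(Y)^{q^n}$. Hence $F=BF^{(1)}$, and
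\begin{equation}\label{eq:growth}
\text{the coefficient of $Y^\nu$ in $F$ has entries in $\cR_n$ whenever $|\nu|<q^n$.}
\end{equation}
As $f^{(n)}\to\be$ in $\HH^{r+1}$, we also have $f=F(t,y)$.

\begin{corollary}\label{cor:mero}
The entries of $\psi$ lie in the fraction field of $\EE$. For large $j$, the vector $\psi^{(j)}$ is regular at $\theta$, and $L(\psi^{(j)}(\theta))=L(\chi^{(j)}(\theta))$ is independent of $j$.
\end{corollary}

\begin{proof}
By \eqref{eq:growth}, the series $F(t,y)$ converges away from the zeros of $\Delta$, and $\omega^{(j)}(\theta)\to1$. The points $\theta^{q^{-j}}$ are distinct. So for large $j$, the vector $\psi_0^{(j)}$ is regular at $\theta$ and $\Phi^{(j)}(\theta)\in\GL_r(L)$.
\end{proof}

\subsection{$\tau$-modules and their Galois groups}\label{sec:tau}
Let $K$ be one of the fields $\Fb(t)\subset L(t)\subset\HH$. A \emph{$\tau$-module} over $K$ is a finite-dimensional $K$-vector space $M$ with a bijection $\tau$ that is semilinear for the twist. In a basis, $\tau x=\Phi_Mx^{(1)}$. These objects form a Tannakian category over $\FF_q(t)$.

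A $\tau$-module is \emph{trivial} if it has a basis fixed by $\tau$. It is \emph{constant} if it comes from a $\tau$-module over $\Fb(t)$ by extension of scalars.

A \emph{tensor space} of $M$ is a finite direct sum of modules $M^{\otimes i}\otimes(M^\vee)^{\otimes j}$. The subquotients of tensor spaces form the category $\langle M\rangle$. Let $\Gamma_M\subset\GL(M)$ be the automorphism group of the forgetful fibre functor on $\langle M\rangle$. It is the stabilizer of all submodules of all tensor spaces, so it is normalized by $\tau$. We use two standard Tannakian facts (see \cite{Del,Mi}); the second is Goursat's lemma.
\begin{itemize}
\item[(T1)] For $W\in\langle M\rangle$, the map $\Gamma_M\to\Gamma_W$ is faithfully flat, and $W^{\Gamma_M}$ is the largest trivial submodule of $W$.
\item[(T2)] If every object common to $\langle M\rangle$ and $\langle N\rangle$ is trivial, then $\Gamma_{M\oplus N}=\Gamma_M\times\Gamma_N$.
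\end{itemize}

Part (3) of the next lemma is a variant over $\HH$ of Gardeyn's semistable filtration \cite{Ga}.

\begin{lemma}\label{lem:const}
\begin{itemize}
\item[(1)] Let $N$ be a $\tau$-module over $\Fb(t)$. Every submodule of $N\otimes K$ comes from a submodule of $N$. Hence subquotients of constant modules are constant, and morphisms between constant modules are defined over $\Fb(t)$.
\item[(2)] A $\tau$-module over $\HH$ with matrix $\Phi\in\GL_r(\HH^\circ)$ is constant.
\item[(3)] Every simple $\tau$-module over $\HH$ is constant.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We may assume $K=\HH$. For a submodule $W$, the reduction $\overline W\subset N$ of $W\cap(N\otimes\HH^\circ)$ is a submodule of the same dimension. The projection $W\to(N/\overline W)\otimes\HH$ has norm $\eta<1$. It commutes with $\tau$, which is bijective and raises norms to the $q$-th power. So $\eta=\eta^q$, whence $\eta=0$. For morphisms, apply this to their graphs.

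(2) Let $\overline\Phi\in\GL_r(\Fb(t))$ be the reduction of $\Phi$. The limit
\begin{equation}\label{eq:limit}
\Psi=\lim_{n\to\infty}\Phi\Phi^{(1)}\cdots\Phi^{(n)}\big(\overline\Phi\,\overline\Phi^{(1)}\cdots\overline\Phi^{(n)}\big)^{-1}
\end{equation}
exists, reduces to the identity, and satisfies $\Phi\Psi^{(1)}=\Psi\overline\Phi$.

(3) A simple module has the form $\HH[\tau]/\HH[\tau]P$, with $P=1+\sum_{i=1}^ra_i\tau^i$. Scaling the generator by an element of $\CC_v^\times$, we arrange that $\max_i\|a_i\|=1$. The reduction $\overline P$ then has degree $s\ge1$.

Consider the pairs $(P_1,P_2)$ in $\HH[\tau]$ with $\deg P_1\le r-s$, $\deg P_2<s$ and norms at most $\|P-\overline P\|$. Send such a pair to the quotient and remainder of $P-\overline P-P_1P_2$ under right division by $\overline P$. This map is a contraction, and its fixed point satisfies $P=(1+P_1)(\overline P+P_2)$. By simplicity, our module is $\HH[\tau]/\HH[\tau](\overline P+P_2)$. Its companion matrix lies in $\GL_s(\HH^\circ)$, so (2) applies.
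\end{proof}

\subsection{The crystalline--de Rham comparison}
We consider $t$-motives up to isogeny (cf.\ \cite{HJ}). Thus a \emph{$t$-motive} over $L$ is a $\tau$-module $M$ over $L(t)$ with an $L[t]$-lattice $M_0$ such that $M_0$ and $\tau M_0$ agree after inverting $t-\theta$. We always compute in a basis of such a lattice.
\begin{itemize}
\item $M$ has \emph{good reduction} if, in some such basis, $\Phi_M$ and $\Phi_M^{-1}$ have entries in $\mathcal O_{\CC_v}[t,(t-\theta)^{-1}]$.
\item $M$ is \emph{pure} if $M\otimes L(\!(1/t)\!)$ has an $L[\![1/t]\!]$-lattice $M_\infty$ with $\tau^sM_\infty=t^dM_\infty$ for some integers $s\ge1$ and $d$.
\item $M$ is \emph{mixed} if it is a successive extension of pure $t$-motives.
\end{itemize}
Tensor products, duals and subquotients of pure $t$-motives are pure $t$-motives, with the induced lattices. For uniformizable $M$ over $\bar k$, the group $\Gamma_M$ is a form of the group of \cite{P08}, since the two come from fibre functors on the same category.

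Let $T$ be a $t$-motive. By Lemma~\ref{lem:const}(1), $T\otimes\HH$ has a largest constant submodule. It equals $D(T)\otimes\HH$ for a canonical $\tau$-module $D(T)$ over $\Fb(t)$, the \emph{crystalline part} of $T$. The matrix $\Psi_T$ of the inclusion satisfies
\[
\Phi_T\Psi_T^{(1)}=\Psi_T\Phi_{D(T)},
\]
which is an equation of type \eqref{eq:diff}.

For $j\ge1$, both $\Phi_T^{(j)}$ and $\Phi_{D(T)}^{(j)}$ are regular and invertible at $\theta$. So $\Psi_T^{(1)}$ is regular at $\theta$, and $L(\Psi_T)_\theta=L(\Psi_T^{(1)}(\theta))$. The matrix $\Psi_T^{(1)}(\theta)$ represents the comparison map from the crystalline part to the de~Rham module $\tau T_0/(t-\theta)\tau T_0$.

\begin{definition}\label{def:periods}
Let $T$ run through the tensor spaces of a $t$-motive $M$. We let $\cP_v(M)$ be the compositum of the fields $L(\Psi_T^{(1)}(\theta))$. We let $U_M\subset\Gamma_{M,\HH}$ be the subgroup that fixes every $D(T)$ pointwise.
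\end{definition}

\begin{remark}
Suppose that $M$ has good reduction. Then $D(M)$ is its reduction, and $\Psi_M$ is the limit \eqref{eq:limit}. This is the isomorphism of \cite[Lemma~3.5.8]{HK}, which is written out for Carlitz motives in \cite[\S3.5]{CWY}. Every $\Psi_T$ is induced by $\Psi_M$. Hence $\cP_v(M)=L(\Psi_M^{(1)}(\theta))$ and $U_M=1$.
\end{remark}

\begin{lemma}\label{lem:unip}
The group $U_M$ is unipotent.
\end{lemma}

\begin{proof}
Let $(W_i)$ be a composition series of $M\otimes\HH$, with $r_i=\dim W_i$. By Lemma~\ref{lem:const}(3), the modules $\det W_i$ and $\det W_i\otimes(W_{i+1}/W_i)$ are constant. They lie in the exterior powers of $M\otimes\HH$ of degrees $r_i$ and $r_i+1$, which embed in tensor powers. So $U_M$ fixes both pointwise. It therefore preserves each $W_i$ and acts trivially on $W_{i+1}/W_i$.
\end{proof}

\section{Algebraic relations among crystalline periods}\label{sec:rel}

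In this section we assume Theorem~\ref{thm:crit}.

\subsection{Functional transcendence}
The following is a difference version of Andr\'e's description of solution algebras \cite{An14}.

\begin{proposition}\label{prop:orbit}
Let $W$ be a $\tau$-module over $L(t)$, and let $\psi\in W\otimes\HH$ be fixed by $\tau$. Then $\trdeg_{L(t)}L(t)(\psi)$ is the dimension of the orbit of $\psi$ under $\Gamma=\Gamma_W$.
\end{proposition}

\begin{proof}
Let $V\in\langle W\rangle$ be the module of polynomial functions on $W$ of degree at most a given bound. Those that vanish at $\psi$ form a submodule. It is $\Gamma$-stable, so its elements vanish on the orbit.

Conversely, let $I\subset V\otimes\HH$ consist of the functions vanishing on the orbit. This is the largest $\Gamma$-stable subspace of the kernel of evaluation at $\psi$, so it is also $\tau$-stable. It remains to show that $I$ is defined over $L(t)$. We prove this for every $V\in\langle W\rangle$ and every subspace $I\ne0$ of $V\otimes\HH$ stable under $\tau$ and $\Gamma$. By induction on $\dim V$, it suffices to find a nonzero submodule of $V$ inside $I$.

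Intersecting $I$ with a composition series of $V$ gives a nonzero $\Gamma$-submodule of $I$ which embeds in $V_0\otimes\HH$, for some simple object $V_0$. The $\Gamma$-socle of $V_0$ is $\tau$-stable, so $V_0$ is a semisimple $\Gamma$-module. It stays semisimple over $\HH$, because $L$ is perfect and $t$ is not a $p$-th power in $\HH$, so that $\HH/L(t)$ is separable.

Hence $\Hom_\Gamma(V_0\otimes\HH,I)\ne0$. This is a submodule of $\Hom(V_0,V)^\Gamma\otimes\HH$, which is trivial by (T1). So it contains a nonzero $\tau$-fixed element. That element is a morphism $V_0\to V$ with image in $I$.
\end{proof}

The next lemma is the only place where mixedness is used.

\begin{lemma}\label{lem:noconst}
If $M$ is a mixed $t$-motive, every constant object of $\langle M\rangle$ is trivial.
\end{lemma}

\begin{proof}
The map $f\mapsto f^{(1)}-f$ is surjective on $\Fb(t)=\Fb\otimes\FF_q(t)$. So extensions of trivial modules over $\Fb(t)$ split. By Lemma~\ref{lem:const}(1), it is then enough to treat a simple object $W=N\otimes L(t)$. Such an object is a pure $t$-motive.

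We have $\det\Phi_W=c(t-\theta)^n$ with $c\in L^\times$. Since $W$ is constant, this also equals $g\,h^{(1)}/h$ with $g\in\Fb(t)^\times$ and $h\in L(t)^\times$. Summing the orders of vanishing at the points $\theta^{q^i}$, $i\in\mathbb Z$, gives $n=0$. Therefore $\tau W_0=W_0$. Taking determinants in the definition of purity, we also get $\tau^sW_\infty=W_\infty$.

Choose a multiple $j$ of $s$ such that $N$ has a form over $\FF_{q^j}(t)$. The map $\tau^j$ is linear on this form. The two lattices show that its powers are bounded at every place. Its eigenvalues are thus roots of unity, and in characteristic $p$ this means that it has finite order. By Galois descent, $N$ is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}
Let $T$ be a tensor space of $M$ and put $N=D(T)\otimes L(t)$. Let $U_T\subset\Gamma_{M,\HH}$ be the pointwise stabilizer of $D(T)$. We regard $\Psi_T$ as a $\tau$-fixed vector of $\Hom(N,T)\otimes\HH$.

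By Lemma~\ref{lem:noconst} and (T2), $\Gamma_{M\oplus N}=\Gamma_M\times\Gamma_N$. Over $\HH$, this group contains the group of $(M\oplus N)\otimes\HH$. That subgroup fixes $\Psi_T$. It also maps onto $\Gamma_{N\otimes\HH}$, which equals $\Gamma_{N,\HH}$ by Lemma~\ref{lem:const}(1). So the orbit of $\Psi_T$ under $\Gamma_M\times\Gamma_N$ is its orbit under $\Gamma_M$, of dimension $\dim\Gamma_M-\dim U_T$.

Proposition~\ref{prop:orbit} and Theorem~\ref{thm:crit} now give
\[
\trdeg_LL(\Psi_T^{(1)}(\theta))\ \le\ \dim\Gamma_M-\dim U_T\ \le\ \trdeg_kL(\Psi_T^{(1)}(\theta)).
\]
As $T$ grows under direct sums, these fields exhaust $\cP_v(M)$. The groups $U_T$ decrease, and eventually equal $U_M$. Together with Lemma~\ref{lem:unip}, this proves the theorem. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:tate}}\label{sec:tate}
Let $L$ be the algebraic closure of the field in the statement. Let $M_0=L[\tau]$ be the $t$-motive of $\phi$, on which $t$ acts by right multiplication by $\phi_t$. We use the basis $1,\tau,\dots,\tau^{r-1}$.

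Define a second $t$-motive $N$ by the basis $x,\tau x,\dots,\tau^{s-1}x,c_1,\dots,c_{r-s}$ and the rules
\[
\tau c_j=c_j,\qquad tx=\rho_t(x)+\sum_j\lambda_jc_j.
\]
Both $\det\Phi_M$ and $\det\Phi_N$ lie in $L^\times\cdot(t-\theta)$.

On any disc, the coordinates of $\tau^nx$ are bounded by $C^{q^n}$ for some $C$. Since $e_\Lambda=\sum e_n\tau^n$ is entire, the vector $e_\Lambda(x)=\sum e_n\tau^nx$ has entire coordinates. As $e_\Lambda(\lambda_j)=0$, we get $t\,e_\Lambda(x)=\phi_t(e_\Lambda(x))$. So $m\mapsto m(e_\Lambda(x))$ commutes with $t$ and $\tau$. Its matrix $\Psi$ is entire and satisfies
\begin{equation}\label{eq:tate}
\Phi_N\Psi^{(1)}=\Psi\Phi_M.
\end{equation}

\begin{lemma}\label{lem:tate-up}
The matrix $\Psi$ is invertible over $\HH$, and $\trdeg_LL(\Psi)_\theta\le r^2-r-1$.
\end{lemma}

\begin{proof}
Reduce both motives modulo $t$ and extend scalars to $\CC_v$. By Lang's theorem, the linear forms $\alpha$ with $\alpha(\tau m)=\alpha(m)^q$ give $\FF_q$-structures on the two dual spaces. To see that $\Psi(0)$ is invertible, it suffices to show that pullback is injective on these forms.

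Such a form on $N$ is determined by $\xi=\alpha(x)$ and $a_j=\alpha(c_j)\in\FF_q$, and these satisfy $\rho_t(\xi)+\sum a_j\lambda_j=0$. If its pullback vanishes, then $e_\Lambda(\xi)=0$, so $\xi\in\Lambda$. The $\lambda_j$ form a basis of $\Lambda$, hence all $a_j=0$ and $\xi=0$. Thus $\Psi(0)$ is invertible.

Put $g=(g_1,\dots,g_r)^{\rm tr}$ and $\eta=(h_1,\dots,h_s,\lambda_1,\dots,\lambda_{r-s})^{\rm tr}$. By the definitions, $\Phi_Mg$ represents $(t-\theta)\cdot1$ and $\Phi_N\eta$ represents $(t-\theta)x$. Also $e_\Lambda(x)=x+\Phi_Nx'$ with $x'$ entire. Applying \eqref{eq:tate} to $g$ gives $\Psi^{(1)}g=\eta+(t-\theta)x'$. Taking determinants in \eqref{eq:tate} gives $\det\Psi\in L^\times\cdot\FF_q(t)^\times$. Therefore
\[
\Psi^{(1)}(\theta)\,g=\eta,\qquad\det\Psi^{(1)}(\theta)\in L^\times.
\]
The matrices with a prescribed nonzero determinant that send $g$ to $\eta$ form a variety of dimension $r^2-r-1$. Since $L(\Psi)_\theta=L(\Psi^{(1)}(\theta))$, the bound follows.
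\end{proof}

\begin{lemma}\label{lem:tate-low}
We have $\Gamma_M=\GL_r$, and $\trdeg_{L(t)}L(t)(\Psi)\ge r^2-1$.
\end{lemma}

\begin{proof}
We use Pink's theorem \cite[Theorem~0.1]{Pi}. It says that if $\phi$ has generic characteristic, is defined over a finitely generated field $L_0$, and has no extra endomorphisms over $\overline{L_0}$, then the Galois image on its $t$-adic Tate module is open in $\GL_r(\FF_q[\![t]\!])$.

A submodule $W$ of a tensor space of $M$ is defined over some such $L_0$. Over $L_0^{\rm sep}(\!(t)\!)$ the module $M$ becomes trivial, and its fixed vectors form the dual of the rational Tate module. The fixed vectors of $W$ span $W$ and form a Galois-stable subspace. By Zariski density, $W$ is stable under $\GL_r$. Hence $\Gamma_M=\GL_r$.

The kernel $G$ of $\Gamma_{M\oplus N}\to\Gamma_N$ is a normal subgroup of $\Gamma_M$. Since $\Gamma_N$ fixes $c_1$, we have $\dim\Gamma_N\le r^2-r$, so $\dim G\ge r\ge2$. Thus $G\supset\SL_r$. As $\Psi$ is invertible, its orbit has dimension at least $r^2-1$. Now apply Proposition~\ref{prop:orbit}.
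\end{proof}

By Theorem~\ref{thm:crit} and the two lemmas, $r^2-1\le\trdeg_kL+(r^2-r-1)$. So $\trdeg_kL\ge r$. \hfill$\Box$

\section{A uniform zero estimate}\label{sec:zero}

\subsection{Coefficient ideals}
We keep the notation of Section~\ref{sec:normal}. Let $S=\FF_q[\![Y]\!]$, with maximal ideal $\fm$. Fix an $\FF_q$-basis $\{\beta\}$ of $\cR$ that contains a basis of each $\cR_n$, and let $\ell(\beta)$ be the least $n$ with $\beta\in\cR_n$. Each $E\in\cR[\![Y]\!]$ has a unique expansion $E=\sum_\beta E_\beta\,\beta$ with $E_\beta\in S$. Let $I(E)\subset S$ be the ideal generated by the $E_\beta$.

Let $X\ge2$ be an integer. An \emph{auxiliary function of degree $X$} is a series
\[
E=P(t,Y,F),\qquad P\in\FF_q[t,Y,Z_0,\dots,Z_r],
\]
where $P$ has degree at most $X$ in $t$, has total degree at most $X$ in $Y$, and is homogeneous of degree $X$ in $Z$. By \eqref{eq:growth},
\begin{equation}\label{eq:tail}
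E_\beta\in\fm^{q^n}\qquad\text{whenever }\ell(\beta)>(n+1)X.
\end{equation}

\begin{theorem}\label{thm:AR}
There is an integer $c=c(a,r,q)$ with the following property. For every auxiliary function $E$ of degree $X$ and every $n\ge0$, each element of $I(E)\cap\fm^{X^c+n}$ is integral over the ideal $\fm^nI(E)$.
\end{theorem}

In the proof we may assume $E\ne0$, and we write $I=I(E)$. Implied constants in this section depend only on $a$, $r$ and $q$.

\subsection{A relation among the twists}
We first show that the valuations of $I$ are governed by polynomial ideals of controlled degree.

\begin{lemma}\label{lem:rel}
There are nonzero ideals $J_j\subset\FF_q[Y]$, indexed by a set of integers $0\le j\le X^{O(1)}$ and generated in degree $X^{O(1)}$, with the following property. For every discrete valuation $w$ of $\operatorname{Frac}S$ whose ring dominates $S$, there are indices $i<j$ with
\[
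(j-i)\,w(I)=w(J_i)-w(J_j).
\]
\end{lemma}

\begin{proof}
Put $s=r+1$, and let $H=q^l$ be the least power of $q$ exceeding $2^a((s+1)X)^s$. For $0\le j<H^{s+1}$, write $j=\sum_{i=0}^sj_iH^i$ in base $H$ and set
\[
E_{[j]}=\prod_{i=0}^s\big(E^{(il)}\big)^{j_i}.
\]
For $i\le s$ we have $F^{(il)}=B^{(il)}\cdots B^{(sl-1)}F^{(sl)}$, and this matrix product has degree less than $H^s$ in $Y$. So $E_{[j]}$ is a polynomial over $\FF_q(t)$ in $Y$ and the $s$ entries of $F^{(sl)}$. Its degree in those entries is less than $(s+1)HX$, and its degree in $Y$ is at most $G=2(s+1)XH^{s+1}$.

We look for a relation
\begin{equation}\label{eq:rel}
\sum_jC_jE_{[j]}=0,\qquad C_j\in\FF_q(t)[Y],\quad\deg_YC_j\le G.
\end{equation}
There are $H^{s+1}\binom{G+a}{a}$ unknowns and at most $((s+1)HX)^s\binom{2G+a}{a}$ linear conditions. Since $\binom{2G+a}{a}\le2^a\binom{G+a}{a}$, the choice of $H$ ensures a nonzero solution. Clear denominators so that $C_j\in\FF_q[t,Y]$. For each nonzero $C_j$, let $J_j$ be the ideal generated by its coefficients as a polynomial in $t$.

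Let $\kappa[\![u]\!]$ be the completed valuation ring of $w$. The ring $\cR[\![Y]\!]$ maps to the domain $(\kappa\otimes\cR)[\![u]\!]$. The $u$-adic order of the image of a series $E'$ is $w(I(E'))$. Since $E^{(1)}=\sum E_\beta^q\beta$, the term $C_jE_{[j]}$ has order $w(J_j)+j\,w(I)$. Two nonzero terms of \eqref{eq:rel} must have the same order, which is the assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:AR}}
Call two $\mathbb Q$-Cartier divisors \emph{comparable} if near every point one of them is at least the other. If comparable divisors have the same value under a valuation dominating a local ring, then they coincide near that point.

\medskip
\noindent\textit{Step 1: a model of polynomial complexity.}
Let $J\subset\FF_q[Y]$ be the product of $(Y)$, of all the $J_j$, and of all the ideals
\[
J_i^{\,j'-i'}J_{j'}^{\,j-i}+J_{i'}^{\,j-i}J_j^{\,j'-i'}\qquad(i<j,\ i'<j').
\]
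It is generated in degree at most $d=X^{O(1)}$. Homogenize its generators to degree $d$, and take the normalized blow-up of $\mathbb P^a$ along the resulting ideal.

Let $\mathcal Z$ be the divisor cut out by this ideal, and $\mathcal H$ the pullback of a hyperplane. Then $\mathcal L=d\mathcal H-\mathcal Z$ is base point free and $\mathcal H+\mathcal L$ is ample. Hence
\begin{equation}\label{eq:bezout}
d^a\ \ge\ (d\mathcal H)^a-\mathcal L^a=\sum_{i=0}^{a-1}\mathcal Z\cdot(d\mathcal H)^i\cdot\mathcal L^{a-1-i}\ \ge\ \sum_{\Theta}\ord_\Theta\mathcal Z,
\end{equation}
where $\Theta$ runs through the prime divisors.

Let $\cX$ be the base change of this blow-up to $\operatorname{Spec}S$. It is proper and birational over $S$. It is normal because $\FF_q[Y]\to S$ is regular. On $\cX$, the ideals $\fm$ and $J_j$ define effective Cartier divisors $D_\fm$ and $D_j$. By the choice of $J$, the divisors
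\[
D_{ij}=(D_i-D_j)/(j-i)\qquad(i<j)
\]
are pairwise comparable. By \eqref{eq:bezout},
\begin{equation}\label{eq:mult}
\ord_\Theta D_{ij}\le d^a\ord_\Theta D_\fm\qquad\text{for every component $\Theta$ of $D_\fm$.}
\end{equation}

\medskip
\noindent\textit{Step 2: the divisor of $I$ descends to $\cX$.}
By further normalized blow-ups we obtain a proper birational map $\pi:\cX'\to\cX$, with $\cX'$ normal, such that $I$ defines a Cartier divisor $D_I$ on $\cX'$ comparable with each $\pi^*D_{ij}$. Let $x$ be a point of the closed fibre of $\cX$. We claim that, for a single pair $(i,j)$,
\begin{equation}\label{eq:descend}
D_I=\pi^*D_{ij}\quad\text{over a neighbourhood of }x.
\end{equation}

Let $\Omega_{ij}\subset\cX'$ be the open set on which $D_I$ and $\pi^*D_{ij}$ coincide. For $x'\in\pi^{-1}(x)$, choose a discrete valuation $w$ dominating the local ring at $x'$. Lemma~\ref{lem:rel} gives $w(D_I)=w(D_{ij})$ for some pair, so $x'\in\Omega_{ij}$. Thus the sets $\Omega_{ij}$ cover $\pi^{-1}(x)$.

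If $x'$ also lies in $\Omega_{i'j'}$, then $w(D_{ij})=w(D_{i'j'})$. Since $w$ dominates the local ring at $x$, we get $D_{ij}=D_{i'j'}$ near $x$. So the traces of the $\Omega_{ij}$ on $\pi^{-1}(x)$ are pairwise equal or disjoint. The fibre is connected by Zariski's theorem, since $\cX$ is normal. Hence it lies in one $\Omega_{ij}$, and \eqref{eq:descend} follows because $\pi$ is proper.

\medskip
\noindent\textit{Step 3: conclusion.}
Choose $c$ with $X^c\ge d^a$, and let $0\ne g\in I\cap\fm^{X^c+n}$. With $x$ and $(i,j)$ as in \eqref{eq:descend}, we check that
\[
\operatorname{div}(g)\ \ge\ D_{ij}+nD_\fm\quad\text{near }x.
\]
Let $\Theta$ be a prime divisor through $x$. If $\Theta$ is not a component of $D_\fm$, then $\ord_\Theta g\ge\ord_\Theta I=\ord_\Theta D_{ij}$ by \eqref{eq:descend}. If it is a component, then $\ord_\Theta g\ge(d^a+n)\ord_\Theta D_\fm$, and we use \eqref{eq:mult}.

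Pulling back, we get $\operatorname{div}(g)\ge D_I+n\pi^*D_\fm$ near the closed fibre of $\cX'$, and hence everywhere. So $g$ is a section of $\fm^nI\,\mathcal O_{\cX'}$. Since $\cX'$ is proper and birational over $S$, the element $g$ is integral over $\fm^nI$. \hfill$\Box$

\section{Specialization at $t=\theta$}\label{sec:crit}

We now fix a solution $\psi$ of \eqref{eq:diff}, together with the data of Section~\ref{sec:normal}. Constants may depend on these data, but not on $X$ or $E$.

\subsection{Non-vanishing}

\begin{proposition}\label{prop:nonvanish}
There is a constant $c_1$ with the following property. If $E$ is an auxiliary function of degree $X$ with $E(t,y)\ne0$, and $Q\ge c_1X\log X$ is a power of $q$, then $E(\theta,y^Q)\ne0$.
\end{proposition}

\begin{proof}
The valuation of $\CC_v$ need not be discrete on $k(y)$, so we first replace it. Put $z=\theta-\varepsilon$, and choose an integer $\nu\ge1$ with $|y_i^\nu/z|<1$ for all $i$. Let $\cA\subset\CC_v$ be the ring of values of power series over $\FF_q(\varepsilon)$ at the elements $z$, $y_i$ and $y_i^\nu/z$. It is a complete Noetherian local domain and is not a field. So it is dominated by a discrete valuation ring. Completing that ring gives an injective local homomorphism $\cA\hookrightarrow\kappa[\![u]\!]$, for some field $\kappa$.

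Write $w=\ord_u$ and $h=w(z)\ge1$. Every nonzero $P_0\in\kappa[t]$ satisfies
\begin{equation}\label{eq:poly}
0\le w(P_0(\theta))\le h\deg P_0.
\end{equation}
Consider the series
\[
E(\theta,y^Q)=\sum_\beta E_\beta(y)^Q\beta(\theta).
\]
We have $\beta(\theta)\in z^{-e\ell(\beta)}\cA$ and $(y_1,\dots,y_a)^{a\nu}\subset z\cA$. By \eqref{eq:tail}, the series converges $z$-adically in $\cA[1/z]$. We may therefore test its vanishing in $\kappa(\!(u)\!)$.

Let $w_0=\min_\beta w(E_\beta(y))$, which is finite because $E(t,y)\ne0$. Let $n_0$ be the least integer with $q^{n_0}>X^c$, and put $\ell_0=(n_0+1)X=O(X\log X)$.

Suppose that $n\ge1$ and $\ell(\beta)>\ell_0+(n-1)X$. By \eqref{eq:tail}, $E_\beta$ lies in $\fm^{q^{n_0+n-1}}\subset\fm^{X^c+n}$. Theorem~\ref{thm:AR} shows that $E_\beta$ is integral over $\fm^nI(E)$. Integral dependence is preserved by the substitution $Y=y$, so $w(E_\beta(y))\ge w_0+n$.

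Put $n_\beta=\max\{1,\lceil(\ell(\beta)-\ell_0)/X\rceil\}$. We can then write
\[
E_\beta(y)=c_\beta u^{w_0}+g_\beta,\qquad c_\beta\in\kappa,\quad w(g_\beta)\ge w_0+n_\beta.
\]
Here $c_\beta=0$ for $\ell(\beta)>\ell_0$, and some $c_\beta$ is nonzero. Consequently
\[
E(\theta,y^Q)=u^{Qw_0}\sum_\beta c_\beta^Q\beta(\theta)+\sum_\beta g_\beta^Q\beta(\theta).
\]
Since $\sum c_\beta^Q\beta$ is a nonzero element of $\kappa\otimes\cR_{\ell_0}$, the first part has valuation at most $Qw_0+eh\ell_0$ by \eqref{eq:poly}. Since $\ell(\beta)\le2\ell_0n_\beta$, each term of the second part has valuation at least
\[
Qw_0+n_\beta(Q-2eh\ell_0).
\]
If $Q>3eh\ell_0$, the first part dominates, and the sum is nonzero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}\label{sec:count}
We have $L(t)(\psi)=L(t)(\psi^{(j)})$ for all $j$. A polynomial relation over $L[t]$ among some entries of $\psi^{(j)}$ may be divided by the largest possible power of $t-\theta$. It then specializes to a nontrivial relation at $\theta$. This proves the first inequality.

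For the second, put $L_0=k(y)\subset L$. The entries of $b$ and $\Phi'$ in \eqref{eq:chi} lie in $\FF_q(t,y)$, and $\Phi'$ is invertible. So there are a matrix $G$ and a polynomial $g$ over $\FF_q[t,Y]$ with $g(t,y)\ne0$ and
\begin{equation}\label{eq:forward}
g(t,y)\,(1,\chi)^{(1)}=G(t,y)\,(1,\chi).
\end{equation}
Fix $j_0$ such that, for all $j\ge j_0$, Corollary~\ref{cor:mero} applies and $g(\theta,y^{q^j})\ne0$. Put $\xi=\chi^{(j_0)}(\theta)$ and
\[
n=\trdeg_{\FF_q}L_0,\qquad m=\trdeg_{L(t)}L(t)(\psi),\qquad m'=\trdeg_{L_0}L_0(\xi).
\]
The field $L(\psi)_\theta$ contains $L_0(\xi)$, which has transcendence degree $n-1+m'$ over $k$. So it suffices to show that $n-1+m'\ge m$.

\medskip
\noindent\textit{The source.}
Recall that $v$ is one of the $y_i$. After renumbering, $y_1,\dots,y_n$ are algebraically independent over $\FF_q$, and $\chi_1,\dots,\chi_m$ are algebraically independent over $L(t)$. Let $\mathcal V_X$ be the $\FF_q$-space of those polynomials $P$ which define auxiliary functions of degree $X$ and involve only $t$, $Y_1,\dots,Y_n$ and $Z_0,\dots,Z_m$. Then
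\[
\dim_{\FF_q}\mathcal V_X\gg X^{1+n+m}.
\]
For $0\ne P\in\mathcal V_X$, we have $E(t,y)=\omega^XP(t,y,1,\chi)\ne0$.

Let $X$ be large, and let $Q=q^j$ be the least power of $q$ with $Q\ge c_1X\log X$. We have $E(\theta,y^Q)=\omega^{(j)}(\theta)^XP(\theta,y^Q,1,\chi^{(j)}(\theta))$. By Proposition~\ref{prop:nonvanish}, the $\FF_q$-linear map
\begin{equation}\label{eq:eval}
\mathcal V_X\longrightarrow L_0(\xi),\qquad P\longmapsto P\big(\theta,y^Q,1,\chi^{(j)}(\theta)\big)
\end{equation}
is injective.

\medskip
\noindent\textit{The target.}
Put $\gamma=\prod_{j_0\le i<j}g(\theta,y^{q^i})\ne0$. Iterating \eqref{eq:forward} shows that $\gamma\cdot(1,\chi^{(j)}(\theta))$ is linear in $(1,\xi)$, with coefficients that are polynomials of degree $O(Q)$ in $(\theta,y)$. So after multiplication by $\gamma^X$, each element of the image of \eqref{eq:eval} is a polynomial over $\FF_q$ of degree $O(QX)$ in $(\theta,y)$ and of degree at most $X$ in $\xi$.

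Let $\xi'$ be a transcendence basis of $L_0(\xi)/L_0$ chosen among the entries of $\xi$. Choose a nonzero $\gamma'\in\FF_q[\theta,y,\xi']$ such that every $\gamma'\xi_i$ is integral over this ring. For $|\nu|\le X$, the element $\gamma'^X\xi^\nu$ is then a combination of a fixed finite set of elements, with coefficients of degree $O(X)$ in $(\theta,y,\xi')$.

The polynomials of degree at most $D$ in $(\theta,y)$ span an $\FF_q$-space of dimension $O(D^n)$. Hence the image of \eqref{eq:eval} has dimension $O\big((QX)^nX^{m'}\big)$.

\medskip
Comparing the two dimensions, and using $Q=O(X\log X)$, we obtain
\[
X^{1+n+m}\ll X^{2n+m'}(\log X)^n
\]
for all large $X$. Therefore $m\le n-1+m'$, as required. \hfill$\Box$

\end{document}
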